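\documentclass[11pt]{article}

\usepackage{hyperref,fullpage,amsmath,amsfonts,xspace,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Fact}{Fact}

\newcommand\mbC{\mathbb{C}}
\newcommand\mbF{\mathbb{F}}
\newcommand\av{\mathbf{E}}
\newcommand\pr{\mathbf{Pr}}
\newcommand\ket[1]{| #1 \rangle}
\newcommand\bra[1]{\langle #1 |}
\newcommand\alice{\textsf{Alice}\xspace}
\newcommand\bob{\textsf{Bob}\xspace}
\newcommand\qcomm{\mathsf{QComm}}
\newcommand\Q{\mathsf{Q}}
\newcommand\F{\mathsf{F}}
\newcommand\I{\mathsf{I}}
\newcommand\D{\mathsf{D}}
\newcommand\per{\mathsf{Per}}
\newcommand\tr{\operatorname{tr}}
\newcommand\SL{\mathrm{SL}}

\begin{document}

\title{\bf Seed states and the failure of direct sum\\ in quantum communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study what a shared seed state is worth to two parties who hold inputs. We first show that quantum communication complexity without prior entanglement obeys no direct sum theorem. For a total Boolean function on $n$ bits, one instance costs $\Omega(n^{1/7})$ qubits, while $n^{1/7}$ instances together cost $O(n^{1/7}\log^3 n)$ qubits. We then give a total Boolean function that entangled parties compute by sending $O(\log^2 n)$ classical bits simultaneously to a referee, and that requires $\Omega(n^{1/7})$ qubits of two-way communication without entanglement. This answers a question of Anselm, Kundu, Lalonde and Nayak (2026).
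\end{abstract}

\section{Introduction}

Jain, Shi, Wei and Zhang \cite{JSWZ12} considered two parties, \alice and \bob, who want to produce a given bipartite state $\rho$. They may start from a shared \emph{seed} state and act locally, or start from nothing and exchange qubits. The least size of a seed is the \emph{correlation complexity} $\Q(\rho)$, and it equals the least number of qubits exchanged. For this task a qubit of seed is worth exactly a qubit of communication.

Now give the parties inputs $x$ and $y$, and ask for the value $f(x,y)$ of a Boolean function. Let $\qcomm(f)$ be the least number of qubits they must exchange to succeed with probability $2/3$ on every input, with public coins and any number of rounds but with no seed. Let $f^m$ be the problem of evaluating $f$ on $m$ pairs of inputs, with all $m$ answers correct with probability $2/3$. The \emph{direct sum problem} asks how $\qcomm(f^m)$ must grow with $m$.

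Classically the cost must grow. Barak, Braverman, Chen and Rao \cite{BBCR13} showed that, up to logarithmic factors, $m$ instances cost at least $\sqrt m$ times as much as one in the public-coin model. With private coins one can save a factor $\log n$ for equality, by paying once for a shared random string and reusing it \cite{FKNN95}. Under a fixed input distribution, the amortized cost can be exponentially smaller than the cost of one instance, both classically \cite{GKR16} and quantumly \cite{ATYY17}. For entanglement-assisted protocols, direct sum theorems hold with one message \cite{JRS05} and with a bounded number of rounds \cite{Tou15}. We know of no earlier two-party example in which polynomially many instances cost about as much as one.

A related question is how much a seed can do when the parties may not talk to each other at all. Entangled simultaneous messages can be exponentially shorter than unentangled ones for a partial function \cite{AG23}, and for relations entanglement can replace a linear amount of two-way quantum communication \cite{HLM25}. Anselm, Kundu, Lalonde and Nayak \cite{AKLN26} recently gave a total function for which entanglement exponentially shortens a one-way message. Their function is easy once \bob may reply. They asked whether, for a total function, entangled classical simultaneous messages can be exponentially shorter than unentangled one-way or two-way quantum communication.

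\subsection*{Our results}

Our first result is that direct sum fails for $\qcomm$ as badly as it can, up to logarithmic factors.

\begin{Thm}\label{res:sum}
For every sufficiently large integer $T$ there is a total Boolean function $F$, with inputs of $n=\Theta(T^7)$ bits, such that $\qcomm(F)\ge T/9$ and, for every $m\ge1$,
\[
\qcomm(F^m)=O\big((T+m\log n)\cdot\log n\cdot\log(2m)\big).
\]
\end{Thm}

For $m=T=\Theta(n^{1/7})$ this gives $\qcomm(F^m)=O(\qcomm(F)\log^3 n)$. So no inequality of the form $\qcomm(f^m)\ge m^{\alpha}\,\qcomm(f)/\mathrm{polylog}(nm)$ holds, for any $\alpha>0$. The same example rules out an XOR lemma. The reason is that a seed can be reused, while communication cannot. Nearly the whole cost of one instance of $F$ goes into creating a seed, after which each instance is cheap. A gap between the costs with and without entanglement would not be enough for this. We need a lower bound that matches the size of the seed.

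Our second result answers the question of \cite{AKLN26}, for two-way and hence also for one-way communication. The function is the problem of Simon \cite{Sim97} without a promise, for a sequence of products in a non-abelian group.

\begin{Thm}\label{res:smp}
Let $N=2^k$ be sufficiently large, let $T\ge N^{1/3}$ be an integer, and let $K=\SL_3(\mbF_q)$ with $q=3^{20NT}$. For $x,y:\mbF_2^{k+1}\to K$, let $\per(x,y)=1$ if and only if the function $v\mapsto x(v)y(v)$ has a nonzero period. The inputs have $n=\Theta(N^2T)$ bits.
\begin{enumerate}
\item With a seed $\sigma$ satisfying $\Q(\sigma)=O(n\log N)$, \alice and \bob can each send one classical message of $O(\log^2N)$ bits to a referee, who outputs $\per(x,y)$ with error at most $1/4$.
\item Every two-way quantum protocol for $\per$ with public coins and a seed $\sigma$ satisfying $\Q(\sigma)\le T$ exchanges at least $N^{1/3}/9$ qubits.
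\end{enumerate}
\end{Thm}

Taking $T=\lceil N^{1/3}\rceil$ gives $O(\log^2n)$ simultaneous bits against $\Omega(n^{1/7})$ interactive qubits. For small $\delta>0$, taking $N=\Theta(n^{\delta})$ shows that the communication stays polynomial even with a seed of size $\Theta(n^{1-2\delta})$.

We have not optimized the exponent $1/7$. Theorem~\ref{res:sum} concerns the model without prior entanglement, and it does not settle the direct sum problem when entanglement is free.

\medskip
Both lower bounds rest on an information inequality. If $u_1,\dots,u_L$ are independent, then a quantum register cannot carry more information about them separately than jointly. We show that this remains nearly true for certain strongly dependent variables, provided the register has small dimension. The simplest example is $g$, $h$ and $gh$ in a quasirandom group. A round-by-round argument in the style of Jain, Radhakrishnan and Sen \cite{JRS03} and Nayak and Touchette \cite{NT17} turns the inequality into a two-way lower bound.

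We take three ideas from \cite{AKLN26}: strings of shifted products $g(i)h(i+b)$, the use of a maximally entangled state over the group to test them, and the insertion of central elements of a Heisenberg group in Step~1 of Lemma~\ref{lem:shift}. Their argument hides one central phase. Ours must hide the entire string.

Section~\ref{sec:pre} collects background and proves the two general lemmas. Section~\ref{sec:sum} proves Theorem~\ref{res:sum}, and Section~\ref{sec:smp} proves Theorem~\ref{res:smp}.

\section{Preliminaries}\label{sec:pre}

\subsection*{Matrices and groups}

We write $[n]=\{1,\dots,n\}$, and $\log$ has base two. The norm $\|\cdot\|_2$ is the Frobenius norm for matrices, and the $L^2$ norm under the uniform distribution for functions. The following is the multivariate Golden--Thompson inequality, combined with Jensen's inequality.

\begin{Fact}[Sutter, Berta and Tomamichel \cite{SBT17}]\label{fact:gt}
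There is a probability density $\beta$ on $\mathbb R$ such that all Hermitian matrices $A_1,\dots,A_r$ satisfy
\[
\tr\exp(A_1+\dots+A_r)\le\int\beta(t)\,\big\|e^{(1+it)A_1/2}\cdots e^{(1+it)A_r/2}\big\|_2^2\,dt .
\]
\end{Fact}

\begin{Def}
Random variables $u_1,\dots,u_L$ are \emph{$\epsilon$-mixing} if all complex functions $f_a$ with $|f_a|\le1$ satisfy
$\big|\av\prod_a f_a(u_a)-\prod_a\av f_a(u_a)\big|\le\epsilon$.
\end{Def}

\begin{Fact}[Gowers \cite{Gow08}; Babai, Nikolov and Pyber \cite{BNP08}]\label{fact:gowers}
Suppose that every nontrivial irreducible complex representation of a finite group has dimension at least $D$. If $g$ and $h$ are independent uniform elements, then $g,h,gh$ are $D^{-1/2}$-mixing.
\end{Fact}

Throughout, $K=\SL_3(\mbF_q)$, where $q$ is a power of $3$. Let $H\le K$ be the Heisenberg group of upper unitriangular matrices. Its center $Z=\{I+aE_{13}:a\in\mbF_q\}$ is a vector space over $\mbF_3$. Every irreducible representation of $H$ that is nontrivial on $Z$ has dimension $q$. The non-identity elements of $Z$ are transvections, and the transvections form a single conjugacy class that generates $K$. Hence a nontrivial representation of $K$ is nontrivial on $Z$, and Fact~\ref{fact:gowers} applies to $K$ with $D=q$. Elements of $K$ are written with $\lceil\log|K|\rceil=\Theta(\log q)$ bits, and unused strings stand for the identity.

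\subsection*{Quantum information and protocols}

The relative entropy $\D(\rho\|\sigma)$ and the mutual information $\I(\cdot:\cdot)$ are measured in nats. The fidelity is $\F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. An \emph{encoding of dimension $d$} of a random variable $X$ is a register $M$ that is in a state $\rho_x$ on $\mbC^d$ when $X=x$. If $u$ is a function of $X$, then $\I(M:u)=\av_s\,\D(\rho^{s}\|\rho)$, where $\rho^s=\av[\rho_X\mid u=s]$ and $\rho=\av\rho_X$. The next fact combines Uhlmann's theorem with the inequality $\D\ge-2\ln\F$; see \cite{Tom16}.

\begin{Fact}\label{fact:uhlmann}
Let $\psi$ and $\phi$ be unit vectors in the same bipartite space, with marginals $\rho$ and $\sigma$ on \bob's side. There is a unitary $A$ on \alice's side with $\|\psi-A\phi\|^2=2-2\F(\rho,\sigma)\le\D(\rho\|\sigma)$.
\end{Fact}

\begin{Fact}[\cite{JSWZ12}]\label{fact:seed}
For an integer $e$, we have $\Q(\sigma)\le e$ if and only if $\sigma$ has a purification, shared between the parties, of Schmidt rank at most $2^e$. In that case $\sigma$ can be generated with $e$ qubits of communication.
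\end{Fact}

Once its public coins are fixed, a protocol is a fixed sequence of steps. In each step one party applies a unitary, controlled by its input register, and sends one qubit. At the end one party obtains the output by a measurement, again controlled by its input register. The seed does not depend on the inputs.

We now prove the two lemmas behind both lower bounds. The first says that mixing variables behave like independent ones toward a small register.

\begin{Lem}\label{lem:info}
Let $0<\delta\le1/2$. Let $u_1,\dots,u_L$ be functions of a random variable $X$ with finite range, and suppose that they are $\epsilon$-mixing with $\epsilon\le(\delta^3/d^4)^L$. Then every encoding $M$ of $X$ of dimension at most $d$ satisfies
\[
\sum_{a=1}^L\I(M:u_a)\le\I(M:X)+4L\delta .
\]
\end{Lem}
\begin{proof}
We may assume that the dimension is $d$. Put $\eta=\delta^2$, and let $M'$ be the encoding $\sigma_x=(1-\eta)\rho_x+\eta I/d$. For every function $u$ of $X$,
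\begin{equation}\label{eq:smooth}
(1-\eta)\I(M:u)-2\delta\le\I(M':u)\le(1-\eta)\I(M:u).
\end{equation}
The upper bound is joint convexity of $\D$. For the lower bound, recall that the entropy of a mixture of two states exceeds their average entropy by an amount between $0$ and the binary entropy of the weights, which here is at most $2\sqrt\eta$.

Let $\sigma=\av\sigma_X$, and let $\tau_a=\av[\sigma_X\mid u_a]$, a function of $u_a$. Put $G=\ln\sigma+\sum_a(\ln\tau_a-\ln\sigma)$. The Gibbs variational principle and Jensen's inequality give
\[
\Delta:=\sum_a\I(M':u_a)-\I(M':X)=\av\tr\sigma_X(G-\ln\sigma_X)\le\ln\av\tr e^{G}.
\]
For real $t$ put $z=(1+it)/2$ and $T_a=\tau_a^{z}\sigma^{-z}$. By Fact~\ref{fact:gt}, $\tr e^G$ is at most an average over $t$ of
\begin{equation}\label{eq:trace}
\|T_L\cdots T_1\sigma^z\|_2^2=\tr\big(T_L\cdots T_1\,\sigma\,T_1^\dag\cdots T_L^\dag\big).
\end{equation}
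We have $T_a\sigma T_a^\dag=\tau_a$ and $\av\tau_a=\sigma$. So if the $u_a$ were independent, with the same marginals, then \eqref{eq:trace} would have expectation $1$.

To compare with the true distribution, expand \eqref{eq:trace} in matrix entries. There are $d^{2L+1}$ terms. Each is an entry of $\sigma$ times a product $\prod_af_a(u_a)$, where $f_a$ is an entry of $T_a$ times the conjugate of an entry of $T_a$. Since $\sigma\ge\eta I/d$, we have $|f_a|\le d/\eta$. Hence the true expectation of \eqref{eq:trace} is at most
\[
1+\epsilon\, d^{2L+1}(d/\eta)^L\le1+\delta^L\le 1+\delta .
\]
Thus $\Delta\le\delta$. By \eqref{eq:smooth}, $\sum_a\I(M:u_a)-\I(M:X)\le(\delta+2L\delta)/(1-\eta)\le4L\delta$.
\end{proof}

\begin{Def}
Let $X$ be uniform on a finite set, and let $u_1,\dots,u_L$ be functions of $X$, each uniformly distributed on a set $\Sigma$. The family $(u_a)$ is \emph{$d$-hidden} if every encoding $M$ of $X$ of dimension at most $d$ satisfies $\sum_a\I(M:u_a)\le\I(M:X)+1$.
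\end{Def}

The second lemma says that it is hard to detect a coincidence between two hidden families.

\begin{Lem}\label{lem:hybrid}
Let $X$ and $Y$ be independent uniform inputs to a Boolean function $f$. Let $(u_a(X))_{a\in[L]}$ and $(v_a(Y))_{a\in[L]}$ be $2^{c+e}$-hidden families with values in the same set $\Sigma$. Suppose that
\[
\pr[f=1]\le0.01\qquad\text{and}\qquad\pr[f=1\mid u_a(X)=v_a(Y)]\ge0.99\quad\text{for all }a .
\]
If a protocol with public coins and a seed $\sigma$ satisfying $\Q(\sigma)\le e$ computes $f$ with error $1/3$ using $c$ qubits, then $c\ge L^{1/3}/9$.
\end{Lem}
\begin{proof}
Let $p_0$ be the acceptance probability on $(X,Y)$, and let $p_a$ be the acceptance probability conditioned on $u_a(X)=v_a(Y)$. The hypotheses give $p_a-p_0>0.3$ for all $a$. So it suffices to show that
\begin{equation}\label{eq:goal}
\av_a|p_a-p_0|\le7\sqrt{c^3/L}.
\end{equation}
We may fix the public coins and assume that there are exactly $c$ steps. By Fact~\ref{fact:seed} we may assume that the seed is pure, with Schmidt rank at most $2^e$.

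For $a\in[L]$ and $s\in\Sigma$, consider two initial states of \alice's input register. The state ``$*$'' is the uniform superposition over all $x$, and the state ``$s$'' is the uniform superposition over those $x$ with $u_a(x)=s$. Define two states of \bob's input register in the same way, using $v_a$. Let $\psi_t^{**},\psi_t^{s*},\psi_t^{*s},\psi_t^{ss}$ be the global states after $t$ steps, where the first superscript is \alice's. The input registers serve only as controls. So, averaged over uniform $s$, the run $ss$ accepts with probability $p_a$, and the runs $s*$ and $*s$ each accept with probability $p_0$.

\emph{What one party learns.} Give \alice a classical input $X$, and give \bob the state $*$. Let $M_t$ consist of all of \bob's registers after $t$ steps. Its state is supported on a subspace $S_t$ that does not depend on $X$ and has dimension at most $2^{e+t}$. This is clear for $t=0$. If \bob receives a qubit, take $S_{t+1}=\mbC^2\otimes S_t$. If he applies a unitary $W$ and sends a qubit, take the span of $(\bra0\otimes I)WS_t$ and $(\bra1\otimes I)WS_t$.

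Also $\I(M_t:X)\le2t\ln2$. Indeed, it starts at zero, it increases by at most $2\ln2$ when \bob receives a qubit, and it does not increase in his own steps. Since $(u_a)$ is hidden, for $1\le t\le c$ we get
\[
\av_a\I(M_t:u_a)\le\theta^2,\qquad\text{where }\theta=\sqrt{3c/L}.
\]
\bob's marginals in $\psi_t^{s*}$ and $\psi_t^{**}$ are the state of $M_t$ given $u_a=s$ and the average state of $M_t$. Fact~\ref{fact:uhlmann} therefore gives unitaries $A_t$, depending on $a$ and $s$ and acting on the registers that \alice holds after step $t$, such that
\[
\epsilon_t=\|\psi_t^{s*}-A_t\psi_t^{**}\|\quad\text{satisfies}\quad\av_{a,s}\,\epsilon_t\le\theta .
\]
By symmetry there are unitaries $B_t$ on \bob's registers such that $\delta_t=\|\psi_t^{*s}-B_t\psi_t^{**}\|$ satisfies $\av_{a,s}\,\delta_t\le\theta$.

\emph{Changing both inputs.} Let $\gamma_t=\|\psi_t^{ss}-A_tB_t\psi_t^{**}\|$. Choose $A_0$ and $B_0$ to act only on the input registers and to map $*$ to $s$. Then $\epsilon_0=\delta_0=\gamma_0=0$. We claim that
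\begin{equation}\label{eq:step}
\gamma_t\le\gamma_{t-1}+\epsilon_{t-1}+\epsilon_t+\delta_{t-1}+\delta_t .
\end{equation}
By symmetry, suppose that step $t$ is \alice's. Before this step, $\|\psi_{t-1}^{ss}-B_{t-1}\psi_{t-1}^{s*}\|\le\gamma_{t-1}+\epsilon_{t-1}$. Her unitary is the same operator in all four runs, and it commutes with $B_{t-1}$. Hence
\[
\|\psi_t^{ss}-B_{t-1}\psi_t^{s*}\|\le\gamma_{t-1}+\epsilon_{t-1}\qquad\text{and}\qquad\|\psi_t^{*s}-B_{t-1}\psi_t^{**}\|=\delta_{t-1}.
\]
The unitaries $A_t$ and $B_{t-1}$ act on disjoint registers. Writing $\approx_\xi$ for distance at most $\xi$, we obtain
\[
B_{t-1}\psi_t^{s*}\ \approx_{\epsilon_t}\ B_{t-1}A_t\psi_t^{**}=A_tB_{t-1}\psi_t^{**}\ \approx_{\delta_{t-1}}\ A_t\psi_t^{*s}\ \approx_{\delta_t}\ A_tB_t\psi_t^{**}.
\]
This proves \eqref{eq:step}.

Suppose that \bob produces the output; the other case is symmetric. We have $\|\psi_c^{ss}-A_c\psi_c^{*s}\|\le\gamma_c+\delta_c$, and $A_c$ does not affect his measurement. Therefore
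\[
\av_a|p_a-p_0|\le\av_{a,s}[\gamma_c+\delta_c]\le4c\theta ,
\]
which gives \eqref{eq:goal}.
\end{proof}

\section{Many instances for the price of one}\label{sec:sum}

This section proves Theorem~\ref{res:sum}. Let $N=T^3$ and $q=3^{20T}$, so that $\log|K|=\Theta(T)$. \alice's input is $x=(g,h)$, where $g\in K^N$ and $h\in K^{2N}$. It defines $N$ strings
\[
u_a(x)=(g_i\cdot h_{i+a})_{i\in[N]}\in K^N,\qquad a\in[N].
\]
\bob's input is a list $y=(y_1,\dots,y_N)$ with $y_a\in K^N$. Call an index $a$ \emph{close} for $(x,y)$ if $y_a$ and $u_a(x)$ agree in more than $N/2$ positions. Call $y$ \emph{admissible} if, for every possible $x$, at most $7$ indices are close for $(x,y)$. \bob can check admissibility by himself. Define
\[
F(x,y)=1\iff y\text{ is admissible and }y_a=u_a(x)\text{ for some }a\in[N].
\]
This is a total function, and its inputs have $n=\Theta(N^2T)=\Theta(T^7)$ bits. We begin with the lower bound.

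\begin{Lem}\label{lem:diag}
For uniform $X=(g,h)$, the family $(u_a)_{a\in[N]}$ is $2^T$-hidden.
\end{Lem}
\begin{proof}
Let $M$ be an encoding of $X$ of dimension at most $d=2^T$. For $i\in[N]$ and $j\in[2N]$, let $W_{ij}=(g_{<i},h_{<j})$. The $i$-th entry of $u_a$ is independent of $W_{i,i+a}$, and the earlier entries are functions of $W_{i,i+a}$. So the chain rule gives
\[
\I(M:u_a)\le\sum_i\I(M:g_i\cdot h_{i+a}\mid W_{i,i+a}).
\]
The pairs $(i,i+a)$ are distinct, and therefore
\begin{equation}\label{eq:cells}
\sum_a\I(M:u_a)\le\sum_{j=1}^{2N}\sum_{i=1}^N\I(M:g_i\cdot h_j\mid W_{ij}).
\end{equation}

Put $\delta=1/(24N^2)$. For large $T$ we have $q>2^{31T}\ge(d^4/\delta^3)^6$. Given any value of $W_{ij}$, the elements $g_i$ and $h_j$ are independent and uniform, and $M$ is an encoding of the pair. Fact~\ref{fact:gowers} and Lemma~\ref{lem:info}, with $L=3$, give
\[
\I(M:g_i\mid W_{ij})+\I(M:h_j\mid W_{ij})+\I(M:g_i\cdot h_j\mid W_{ij})\le\I(M:(g_i,h_j)\mid W_{ij})+12\delta .
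\]
By the chain rule this says that
\[
\I(M:g_i\cdot h_j\mid W_{ij})\le\I(M:h_j\mid g_{\le i},h_{<j})-\I(M:h_j\mid g_{<i},h_{<j})+12\delta .
\]
The sum over $i$ telescopes, and it is at most $\I(M:h_j\mid g,h_{<j})+12N\delta$. Summing over $j$, we see that \eqref{eq:cells} is at most $\I(M:h\mid g)+24N^2\delta\le\I(M:X)+1$.
\end{proof}

\begin{Lem}\label{lem:lower}
$\qcomm(F)\ge T/9$.
\end{Lem}
\begin{proof}
Suppose that a protocol uses $c\le T$ qubits, since otherwise there is nothing to prove. We apply Lemma~\ref{lem:hybrid} with $e=0$, $L=N$ and $v_a(y)=y_a$. The family $(u_a)$ is hidden by Lemma~\ref{lem:diag}. The family $(v_a)$ is hidden because its members are independent.

On independent inputs, $\pr[F=1]\le N|K|^{-N}$. Now condition on $Y_a=u_a(X)$. The other strings $Y_b$ remain independent and uniform. For a fixed $x'$, each index $b\ne a$ is close for $(x',Y)$ with probability at most $2^N|K|^{-N/2}$. So the probability that, for some $x'$, seven indices other than $a$ are close is at most
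\[
|K|^{3N}\cdot N^7\cdot\big(2^N|K|^{-N/2}\big)^7=N^7\,2^{7N}|K|^{-N/2}=o(1).
\]
Outside this event $Y$ is admissible, and so $F=1$. Lemma~\ref{lem:hybrid} gives $c\ge N^{1/3}/9=T/9$.
\end{proof}

Next we show that a seed only slightly larger than this lower bound makes $F$ easy. Let
\[
\ket\Phi=|K|^{-1/2}\sum_{\kappa\in K}\ket\kappa\ket\kappa .
\]

\begin{Lem}\label{lem:protocol}
For $0<\epsilon\le1/3$, the function $F$ has a protocol with error $\epsilon$ and no public coins that uses a pure seed $\sigma$ with $\Q(\sigma)=O(T\log n\log(1/\epsilon))$ and exchanges $O(\log^2n\log(1/\epsilon))$ qubits.
\end{Lem}
\begin{proof}
If $y$ is not admissible, \bob says so and the output is $0$. Assume from now on that it is admissible.

Let $J=(\{0\}\times[N])\cup(\{1\}\times[2N])$, and put $w_{(0,i)}=g_i$ and $w_{(1,j)}=h_j^{-1}$. \alice prepares a uniform superposition over $r\in J$. Controlled on $r$, she multiplies her half of a copy of $\ket\Phi$ on the left by $w_r^{-1}$. She then sends the register holding $r$ to \bob. The joint state is
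\[
|K|^{-1/2}\sum_{\kappa\in K}\ket\kappa\otimes\ket{\psi_\kappa},\qquad\text{where }\ket{\psi_\kappa}=(3N)^{-1/2}\sum_{r\in J}\ket r\ket{w_r\kappa}
\]
is on \bob's side.

For $a\in[N]$, let $R_a$ exchange the basis vectors $\ket{(1,i+a)}\ket\lambda$ and $\ket{(0,i)}\ket{y_a(i)\lambda}$, for all $i\in[N]$ and $\lambda\in K$, and let it fix the other basis vectors. Then $(I+R_a)/2$ is a projector known to \bob. If $y_a(i)=g_ih_{i+a}$, then $R_a$ exchanges the two terms of $\ket{\psi_\kappa}$ at $(0,i)$ and $(1,i+a)$. Otherwise it maps both to vectors orthogonal to $\ket{\psi_\kappa}$. So if $y_a$ and $u_a(x)$ differ in $\ell$ positions, the projector accepts with probability $1-\ell/(3N)$. This is $1$ if $y_a=u_a(x)$, and at most $5/6$ if $a$ is not close.

The parties prepare $t=\lceil4\log N\rceil$ copies of this state, so that $(5/6)^t\le1/N$. Call the joint state $\ket\Psi$. Let $\Pi_a=((I+R_a)/2)^{\otimes t}$ and $S=\sum_a\Pi_a$. At most $7$ indices are close, so $\bra\Psi S\ket\Psi\le8$. \bob performs the pretty good measurement \cite{HW94}, with operators $S^{-1/2}\Pi_aS^{-1/2}$ on the support of $S$, completed arbitrarily elsewhere. Suppose that $y_a=u_a(x)$. Then $\Pi_a\ket\Psi=\ket\Psi$, so $\ket\Psi$ lies in the support of $S$. By Jensen's inequality, the outcome is $a$ with probability
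\[
\big\|\Pi_aS^{-1/2}\ket\Psi\big\|^2\ge\bra\Psi S^{-1/2}\ket\Psi^2\ge\bra\Psi S\ket\Psi^{-1}\ge1/8 .
\]

\bob sends his outcome $b$, together with a private-coin equality fingerprint of $y_b$ that has $O(\log n)$ bits and one-sided error $1/100$. \alice accepts if the fingerprint matches $u_b(x)$. She accepts with probability at least $1/8$ if $F=1$, and at most $1/100$ if $F=0$. This uses $O(\log^2n)$ qubits and $t$ copies of $\ket\Phi$. Running it $O(\log(1/\epsilon))$ times on fresh copies and applying a threshold gives error $\epsilon$.
\end{proof}

It remains to reuse the seed. We do so by the standard method of computing, copying the answer and uncomputing \cite{CDNT98}.

\begin{Lem}\label{lem:reuse}
Suppose that a Boolean function $f$ has a protocol with a pure seed $\sigma$, no public coins, $c$ qubits of communication and error at most $\epsilon=1/(18m^2)$. Then $\qcomm(f^m)\le\Q(\sigma)+2cm$.
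\end{Lem}
\begin{proof}
The parties generate $\sigma$ once, by Fact~\ref{fact:seed}. For each instance they run the protocol unitarily, copy its output onto a fresh qubit, and then run the protocol backwards. This costs $2c$ qubits.

If this procedure starts from $\sigma$ and clean ancillas, the component with the wrong output has norm at most $\sqrt\epsilon$. So the final state is within $\sqrt{2\epsilon}$ of the state that consists of $\sigma$, clean ancillas and the correct answer. The procedure is unitary, so these errors add. After $m$ instances the state is within $m\sqrt{2\epsilon}=1/3$ of a state that holds all $m$ correct answers. Measuring gives all of them with probability at least $8/9$.
\end{proof}

Theorem~\ref{res:sum} follows from Lemmas~\ref{lem:lower}, \ref{lem:protocol} and~\ref{lem:reuse}.

\section{Simultaneous messages against interaction}\label{sec:smp}

This section proves Theorem~\ref{res:smp}. We start with the protocol. Its point is that two local multiplications write the product $x(v)y(v)$ into a copy of $\ket\Phi$, with no communication. For an abelian group, a public random character would let a one-way quantum protocol do the same work without entanglement.

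\begin{proof}[Proof of Theorem~\ref{res:smp}, part 1]
Let $V=\mbF_2^{k+1}$ and $\gamma(v)=x(v)y(v)$, and let $P\le V$ be the subspace of periods of $\gamma$. For $\lambda\in K$ put $\ket{\Phi_\lambda}=|K|^{-1/2}\sum_\kappa\ket{\lambda\kappa}\ket\kappa$. These states are orthonormal. If \alice multiplies her half of $\ket\Phi$ on the left by $\lambda$, and \bob multiplies his half on the left by $\mu^{-1}$, the result is $\ket{\Phi_{\lambda\mu}}$.

The parties share $|V|^{-1/2}\sum_v\ket v\ket v$ and one copy of $\ket\Phi$ for each $t\in V$. Controlled on their own registers holding $v$, they apply $x(v+t)$ and $y(v+t)^{-1}$ to copy $t$. The state becomes
\[
|V|^{-1/2}\sum_v\ket v\ket v\ket{E_v},\qquad\text{where }\ket{E_v}=\bigotimes_{t\in V}\ket{\Phi_{\gamma(v+t)}}.
\]
The inner product of $\ket{E_v}$ and $\ket{E_{v'}}$ is $1$ if $v+v'\in P$, and $0$ otherwise. Each party applies the Hadamard transform to its register holding $v$, measures it, and sends the outcome to the referee. The outcomes $\alpha,\beta\in V$ occur with probability
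\[
|V|^{-3}\sum_{v,v':\,v+v'\in P}(-1)^{(\alpha+\beta)\cdot(v+v')} .
\]
Hence $\alpha+\beta$ is uniform on $P^\perp$.

The parties do this $k+3$ times in parallel. The referee outputs $1$ if and only if the $k+3$ sums fail to span $V$. If $P\ne\{0\}$, they never span. If $P=\{0\}$, a union bound over hyperplanes shows that they fail to span with probability at most $2^{k+1}2^{-(k+3)}=1/4$. Each message has $O(k^2)$ bits, and the seed has correlation complexity $O(kN\log|K|)=O(n\log N)$.
\end{proof}

For the lower bound we must hide strings that use every entry of the input. The ordering argument of Lemma~\ref{lem:diag} does not apply to these, so we prove directly that all the strings are jointly mixing. We need a character estimate. It can be read from the character table of $K$, and general bounds of this kind are due to Gluck \cite{Glu95}. We include a short proof.

\begin{Lem}\label{lem:char}
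If $\pi$ is a nontrivial irreducible representation of $K$ and $\zeta$ is a transvection, then $|\tr\pi(\zeta)|/\dim\pi=O(1/q)$.
\end{Lem}
\begin{proof}
Let $\tau$ be the normalized trace, and let $\|A\|_\tau^2=\tau(A^\dag A)$. The number $\lambda=\tau(\pi(\zeta))$ is the same for all transvections. It is real and less than $1$. For $i\ne j$, let $P_{ij}$ project onto the vectors fixed by the root subgroup $\{I+aE_{ij}:a\in\mbF_q\}$. Averaging over this subgroup gives $\varphi:=\tau(P_{ij})=\lambda+(1-\lambda)/q$.

Two root subgroups in the same row or column generate a group of order $q^2$ whose non-identity elements are transvections. So their projectors $P,P'$ satisfy $\tau(PP')=\lambda+(1-\lambda)/q^2$. Hence $\|P-P'\|_\tau^2\le2\xi^2$, where $\xi^2=(1-\lambda)/q$. Such pairs connect all six root subgroups, so $P_{13}$ is within $O(\xi)$ of every $P_{ij}$. It follows that
\[
\|\pi(\kappa)P_{13}\pi(\kappa)^{-1}-P_{13}\|_\tau=O(\xi)
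\]
for every $\kappa$ in a root subgroup. By Gaussian elimination, every element of $K$ is a product of $O(1)$ such elements, so the bound holds for all $\kappa\in K$.

Averaging over $\kappa$ and using Schur's lemma, we get $\varphi(1-\varphi)=\|\varphi I-P_{13}\|_\tau^2=O(\xi^2)$. Since $1-\varphi=(1-\lambda)(1-1/q)$, this gives $\varphi=O(1/q)$. Therefore $|\lambda|=O(1/q)$.
\end{proof}

\begin{Lem}\label{lem:shift}
Let $B=\mbF_2^k$ and $N=2^k$, and let $g,h:B\to K$ be independent and uniform. Then the $N$ strings $u_b=(g(i)h(i+b))_{i\in B}$, for $b\in B$, are $O(N/\sqrt q)$-mixing.
\end{Lem}
\begin{proof}
Fix functions $f_b$ on $K^B$ with $|f_b|\le1$. For $z=(z_b)\in Z^B$ let
\[
\Gamma(z)=\av_{g,h}\prod_{b\in B}f_b\big((g(i)\,z_b\,h(i+b))_{i\in B}\big).
\]
We must compare $\Gamma(1)$ with $\prod_b\av f_b$. We show that both are close to $\av_z\Gamma(z)$.

\medskip
\emph{Step 1: inserting independent central elements.} For a linear form $\ell:B\to\mbF_2$ and $\zeta\in Z$, let $z^{\ell,\zeta}$ be obtained from $z$ by multiplying $z_b$ by $\zeta$ whenever $\ell(b)=0$. We claim that for all $z$ and $\ell$,
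\begin{equation}\label{eq:twist}
\big|\Gamma(z)-\av_{\zeta\in Z}\Gamma(z^{\ell,\zeta})\big|\le1/q .
\end{equation}
Take independent uniform $a_0,a_1,c_0,c_1\in H$. Replace $g(i)$ by $g(i)a_{\ell(i)}$ and $h(j)$ by $c_{\ell(j)}h(j)$. This does not change the distribution of $(g,h)$. Since $z_b$ commutes with $H$, entry $i$ of string $b$ becomes
\[
g(i)\,z_b\cdot a_{\ell(i)}c_{\ell(i)+\ell(b)}\cdot h(i+b).
\]
So for fixed $g$ and $h$, the product over $b$ has the form $\phi(a_0c_0,a_1c_1)\,\chi(a_0c_1,a_1c_0)$. Here $\phi$ collects the factors with $\ell(b)=0$, $\chi$ collects the others, and $|\phi|,|\chi|\le1$. Averaging over $\zeta$ replaces $\phi$ by its orthogonal projection $\bar\phi(s,t)=\av_\zeta\phi(\zeta s,\zeta t)$.

The elements $s=a_0c_1$, $t=a_1c_0$ and $r=c_1^{-1}c_0$ are independent and uniform in $H$, and $(a_0c_0,a_1c_1)=(sr,tr^{-1})$. By the Cauchy--Schwarz inequality, it is enough to bound $\|C(\phi-\bar\phi)\|_2$ by $1/q$, where
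\[
(C\phi)(s,t)=\av_r\,\phi(sr,tr^{-1}).
\]
On the isotypic component of an irreducible representation $\pi\otimes\pi'$ of $H\times H$, the operator $C$ acts as multiplication by $\av_r\,\pi(r)\otimes\pi'(r)^{-1}$. By Schur orthogonality, this matrix is zero if $\pi\not\cong\pi'$, and it is the swap operator divided by $\dim\pi$ if $\pi=\pi'$. The function $\phi-\bar\phi$ has norm at most $1$. It lies in the components for which the product of the two central characters is nontrivial. If $\pi=\pi'$ in such a component, then $\pi$ is nontrivial on $Z$, so $\dim\pi=q$. This proves \eqref{eq:twist}.

Start from $z=1$, and apply \eqref{eq:twist} once for each of the $N$ forms $\ell$, with independent elements $\zeta$. The indicator functions of the sets $\{b:\ell(b)=0\}$ have the same span over $\mbF_3$ as the functions $(-1)^{\ell(b)}$. The latter form a basis of $\mbF_3^B$, because $N$ is invertible modulo $3$. So the resulting $z$ is uniform on $Z^B$, and
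\[
|\Gamma(1)-\av_z\Gamma(z)|\le N/q .
\]

\medskip
\emph{Step 2: one central element randomizes a whole string.} The $z_b$ are now independent. Hence
\[
\av_z\Gamma(z)=\av_{g,h}\prod_b\tilde f_b(g,h),\qquad\text{where }\tilde f_b(g,h)=\av_{\zeta\in Z}\,f_b\big((g(i)\zeta h(i+b))_i\big).
\]
Fix $b$, and let $f=f_b-\av f_b$. For $\zeta,\zeta'\in Z$, the string $w=(g(i)\zeta h(i+b))_i$ is uniform and independent of $g$. Replacing $\zeta$ by $\zeta'$ multiplies $w_i$ on the left by $g(i)\zeta'\zeta^{-1}g(i)^{-1}$. Expanding the square therefore gives
\[
\av_{g,h}\big|\tilde f_b-\av f_b\big|^2=\av_{\zeta\in Z}\langle f,\Lambda_\zeta f\rangle ,
\]
where $\Lambda_\zeta$ is convolution with the uniform distribution on the conjugacy class of $(\zeta,\dots,\zeta)$ in $K^B$.

On the isotypic component of $\bigotimes_i\pi_i$, the operator $\Lambda_\zeta$ is a scalar of modulus $\prod_i|\tr\pi_i(\zeta)|/\dim\pi_i$. Since $f$ has mean zero, it lies in the components in which some $\pi_i$ is nontrivial. For $\zeta\ne1$ these scalars are $O(1/q)$, by Lemma~\ref{lem:char}, and $\zeta=1$ has probability $1/q$. Thus $\av|\tilde f_b-\av f_b|=O(1/\sqrt q)$. Replacing the factors $\tilde f_b$ by their means one at a time, we get
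\[
\Big|\av_z\Gamma(z)-\prod_b\av f_b\Big|=O(N/\sqrt q).\qedhere
\]
\end{proof}

We can now finish the proof of the second theorem.

\begin{proof}[Proof of Theorem~\ref{res:smp}, part 2]
Suppose that a protocol uses $c$ qubits and a seed with $\Q(\sigma)\le T$. We may assume that $c\le T$, since $T\ge N^{1/3}$. Write $\mbF_2^{k+1}=\mbF_2\times B$. For $b\in B$ define
\[
u_b(x)=\big(x(1,i)^{-1}x(0,i+b)\big)_{i\in B},\qquad v_b(y)=\big(y(1,i)\,y(0,i+b)^{-1}\big)_{i\in B}.
\]
Then $(1,b)$ is a period of $v\mapsto x(v)y(v)$ if and only if $u_b(x)=v_b(y)$.

For uniform inputs, each of these strings is uniform on $K^B$, and both families have the form treated in Lemma~\ref{lem:shift}. So they are $\epsilon$-mixing with $\epsilon=O(N/\sqrt q)$. Put $d=2^{2T}$ and $\delta=1/(4N)$. We have
\[
(d^4/\delta^3)^N=2^{8NT}(4N)^{3N},\qquad\sqrt q>2^{15NT},\qquad T\ge N^{1/3}.
\]
Hence $\epsilon\le(\delta^3/d^4)^N$ for large $N$. By Lemma~\ref{lem:info}, both families are $2^{2T}$-hidden.

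On independent uniform inputs, the products $x(v)y(v)$ are independent and uniform, so $\pr[\per=1]\le2N|K|^{-N}$. Conditioned on $u_b=v_b$, we always have $\per=1$. Lemma~\ref{lem:hybrid}, with $e=T$ and $L=N$, gives $c\ge N^{1/3}/9$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKLN26}
Ryan Anselm, Srijita Kundu, Olivier Lalonde, and Ashwin Nayak.
\newblock An exponential separation between entanglement-assisted and unassisted one-way quantum communication.
\newblock arXiv:2610.02099, 2026.

\bibitem{ATYY17}
Anurag Anshu, Dave Touchette, Penghui Yao, and Nengkun Yu.
\newblock Exponential separation of quantum communication and classical information.
\newblock In {\em Proceedings of the 49th ACM Symposium on Theory of Computing}, 2017.

\bibitem{AG23}
Srinivasan Arunachalam and Uma Girish.
\newblock Trade-offs between entanglement and communication.
\newblock arXiv:2306.01233, 2023.

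\bibitem{BNP08}
L\'aszl\'o Babai, Nikolay Nikolov, and L\'aszl\'o Pyber.
\newblock Product growth and mixing in finite groups.
\newblock In {\em Proceedings of the 19th ACM-SIAM Symposium on Discrete Algorithms}, 2008.

\bibitem{BBCR13}
Boaz Barak, Mark Braverman, Xi Chen, and Anup Rao.
\newblock How to compress interactive communication.
\newblock {\em SIAM Journal on Computing}, 42(3):1327--1363, 2013.

\bibitem{CDNT98}
Richard Cleve, Wim van Dam, Michael Nielsen, and Alain Tapp.
\newblock Quantum entanglement and the communication complexity of the inner product function.
\newblock arXiv:quant-ph/9708019, 1997.

\bibitem{FKNN95}
Tom\'as Feder, Eyal Kushilevitz, Moni Naor, and Noam Nisan.
\newblock Amortized communication complexity.
\newblock {\em SIAM Journal on Computing}, 24(4):736--750, 1995.

\bibitem{GKR16}
Anat Ganor, Gillat Kol, and Ran Raz.
\newblock Exponential separation of information and communication for Boolean functions.
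\newblock {\em Journal of the ACM}, 63(5), 2016.

\bibitem{Glu95}
David Gluck.
\newblock Sharper character value estimates for groups of Lie type.
\newblock {\em Journal of Algebra}, 174(1):229--266, 1995.

\bibitem{Gow08}
W.~Timothy Gowers.
\newblock Quasirandom groups.
\newblock {\em Combinatorics, Probability and Computing}, 17(3):363--387, 2008.

\bibitem{HLM25}
Atsuya Hasegawa, Fran\c{c}ois Le Gall, and Augusto Modanese.
\newblock Maximum separation of quantum communication complexity with and without shared entanglement.
\newblock arXiv:2505.16457, 2025.

\bibitem{HW94}
Paul Hausladen and William Wootters.
\newblock A `pretty good' measurement for distinguishing quantum states.
\newblock {\em Journal of Modern Optics}, 41(12):2385--2390, 1994.

\bibitem{JRS03}
Rahul Jain, Jaikumar Radhakrishnan, and Pranab Sen.
\newblock A lower bound for the bounded round quantum communication complexity of set disjointness.
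\newblock In {\em Proceedings of the 44th IEEE Symposium on Foundations of Computer Science}, 2003.

\bibitem{JRS05}
Rahul Jain, Jaikumar Radhakrishnan, and Pranab Sen.
\newblock Prior entanglement, message compression and privacy in quantum communication.
\newblock In {\em Proceedings of the 20th IEEE Conference on Computational Complexity}, 2005.

\bibitem{JSWZ12}
Rahul Jain, Yaoyun Shi, Zhaohui Wei, and Shengyu Zhang.
\newblock Correlation/Communication complexity of generating bipartite states.
\newblock arXiv preprint, March 2012.

\bibitem{NT17}
Ashwin Nayak and Dave Touchette.
\newblock Augmented index and quantum streaming algorithms for DYCK(2).
\newblock In {\em Proceedings of the 32nd Computational Complexity Conference}, 2017.

\bibitem{Sim97}
Daniel Simon.
\newblock On the power of quantum computation.
\newblock {\em SIAM Journal on Computing}, 26(5):1474--1483, 1997.

\bibitem{SBT17}
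David Sutter, Mario Berta, and Marco Tomamichel.
\newblock Multivariate trace inequalities.
\newblock {\em Communications in Mathematical Physics}, 352:37--58, 2017.

\bibitem{Tom16}
Marco Tomamichel.
\newblock {\em Quantum Information Processing with Finite Resources}.
\newblock Springer, 2016.

\bibitem{Tou15}
Dave Touchette.
\newblock Quantum information complexity.
\newblock In {\em Proceedings of the 47th ACM Symposium on Theory of Computing}, 2015.

\end{thebibliography}

\end{document}
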